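\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\om}{\omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\fac}{\preccurlyeq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\title[The complexity of weak isomorphism]{The complexity of classifying K-automorphisms up to weak isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

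\begin{abstract}
We show that Sinai's relation of weak isomorphism between ergodic
measure-preserving transformations is a complete analytic equivalence
relation, and that the factor relation is a complete analytic quasiorder.
Both statements hold already for (1) K-automorphisms of any prescribed
entropy $h\in\,]0,\infty]$, and (2) mixing transformations of entropy zero.
Hence weak isomorphism is strictly more complex than isomorphism, and some
K-automorphism has a non-Borel weak isomorphism class. The proof realises the
method of normal trees of Ferenczi, Louveau and Rosendal by random walks in
random sceneries.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a class of objects resists classification, it is common to ask for less.
One replaces isomorphism by a coarser equivalence, hoping that fewer classes
will be easier to describe. Whether anything is gained is a question about the
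relative difficulty of two classification problems. Descriptive set theory
gives it an exact meaning, once the objects are coded as points of a standard
Borel space.

\begin{defi}
Let $E$ and $F$ be binary relations on standard Borel spaces $X$ and $Y$. A
\emph{Borel reduction} of $E$ to $F$ is a Borel map $f\colon X\to Y$ such that
$xEx'$ holds exactly when $f(x)Ff(x')$ does. An analytic equivalence relation
is \emph{complete} if every analytic equivalence relation has a Borel
reduction to it. Complete analytic quasiorders are defined in the same way.
\end{defi}

Louveau and Rosendal \cite{LR} found the first natural complete relations.
Ferenczi, Louveau and Rosendal \cite{FLR} then showed that isomorphism of
separable Banach spaces is complete, and their work has been applied recently
to procountable groups \cite{DDSWY}. The idea of \cite{FLR} is to treat the two
directions of a reduction differently. One builds an object from each tree
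coding an analytic set. For the positive direction one has to use only a very
strong relation between the trees. For the negative direction it is enough to
recover the coded set, by asking which of a family of simple test objects occur
inside the given one.

Ergodic theory has a classical instance of asking for less. Before Bernoulli
shifts were classified, Sinai \cite{Si} called two transformations
\emph{weakly isomorphic} if each is a factor of the other, and he proved that
entropy classifies Bernoulli shifts up to this relation. Ornstein later proved
the same for isomorphism, and showed that there are K-automorphisms which are
not Bernoulli \cite{Or}. Isomorphism of ergodic transformations is now known to
be very complicated \cite{Hj,FW,FRW}. This leaves the question of how hard
Sinai's coarser classification problem is, in particular for the
K-automorphisms, where entropy had been expected to suffice.

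We answer this question. Weak isomorphism is as complex as an analytic
equivalence relation can be, even among K-automorphisms of one fixed entropy.
Passing from isomorphism to weak isomorphism therefore makes the
classification problem strictly harder.

\section{Notation and concepts of ergodic theory}

A \emph{system} is an invertible measure-preserving transformation of a
standard probability space, and null sets are ignored. We write $V\fac W$ if
$V$ is a \emph{factor} of $W$, that is, if there is a measure-preserving map
$\pi$ with $\pi W=V\pi$. The entropy of $W$ is $h(W)$, and its \emph{Pinsker
algebra} is its largest factor of entropy zero. A \emph{K-automorphism} is a
system whose Pinsker algebra is trivial. The shift on any space of two-sided
sequences is written $\sigma$, and $\T=\R/\Z$ carries Haar measure.

Besides the ergodic theorem and the Abramov--Rokhlin entropy formula, we use
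the following standard facts.
\begin{itemize}
\item[(F1)] A mixing stationary Markov chain with finitely many states is
isomorphic to a Bernoulli shift \cite{FO}. Bernoulli shifts of equal entropy
are isomorphic \cite{Or}.
\item[(F2)] Let $B$ be a Bernoulli shift. Every invariant set of $B\times W$ is
measurable with respect to the second factor. If $W$ is ergodic, so is every
set in the Pinsker algebra of $B\times W$ \cite[Chapters 3 and 18]{Gl}.
\item[(F3)] Let $f$ be a real function of finitely many independent random
variables. If changing the $j$th variable changes $f$ by at most $c_j$, then
$\operatorname{Var}f\leq\sum_jc_j^2$. This is a form of the Efron--Stein
inequality \cite[Section 3.2]{BLM}.
\end{itemize}

Let $\mathsf T=(2\times\om)^{<\om}$. Its elements, called \emph{nodes}, are
pairs $t=(u,s)$ of sequences of the same length, and $u_t=u\in2^{<\om}$ is the
\emph{type} of $t$. We write $r\subseteq t$ if $r$ is an initial segment of
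$t$, allowing $r=t$. A \emph{tree} is a non-empty subset of $\mathsf T$ that is
closed under initial segments. For descriptive set theory we follow \cite{Ke}.

\section{The standard Borel space of measure-preserving transformations}

Our space of systems is the Polish group $\Aut$ of all automorphisms of
$[0,1]$ with Lebesgue measure, in the weak topology. Isomorphism is conjugacy
in this group. The measure-preserving embeddings of the measure algebra into
itself form a Polish space under pointwise convergence, and it is a closed
condition for such an embedding to intertwine $V$ and $W$. So $\fac$ is an
analytic quasiorder on $\Aut$, and weak isomorphism is an analytic equivalence
relation.

Our examples arise in a slightly different form. We shall have one Borel
automorphism of a standard Borel space, and a Borel family $(\mu_T)$ of
non-atomic invariant probability measures. Identify the space with a Borel
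subset of $\R$. The distribution function of $\mu_T$ is then an isomorphism
onto Lebesgue measure, and both it and its quantile inverse are jointly Borel
in $T$ and the point. Conjugating by it turns the family into a Borel map with
values in $\Aut$.

\section{Results}

Weakly isomorphic systems need not be isomorphic. The first example is due to
Polit \cite{Po}, and Rudolph \cite{Ru} obtained others from a transformation
with minimal self-joinings. Combining Rudolph's transformation with the trees
of \cite{FLR} gives our first result, whose proof is short.

\begin{thm}\label{zero}
Every analytic quasiorder has a Borel reduction to the factor relation, and
every analytic equivalence relation has a Borel reduction to weak isomorphism,
whose values are mixing transformations of entropy zero.
\end{thm}

Minimal self-joinings are not available in positive entropy. By Sinai's
theorem, every ergodic system of positive entropy has many Bernoulli factors,
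and a factor map may rearrange these freely. Ornstein and Shields \cite{OS}
constructed continuum many non-isomorphic K-automorphisms of equal entropy,
Feldman \cite{Fe} showed that K-automorphisms admit no complete numerical Borel
invariant for isomorphism, and Hoffman \cite{Ho} constructed two
K-automorphisms that are weakly isomorphic but not isomorphic. Our main result
is the following.

\begin{thm}\label{main}
Let $0<h\leq\infty$. Every analytic quasiorder has a Borel reduction to the
factor relation, and every analytic equivalence relation has a Borel reduction
to weak isomorphism, whose values are K-automorphisms of entropy $h$.
\end{thm}

All these systems have countable Lebesgue spectrum. So entropy and spectral
type, the two classical invariants of weak isomorphism, are constant on them.

Theorem \ref{main} should be compared with what is known for other relations.
Hjorth \cite{Hj} and Foreman and Weiss \cite{FW} showed that countable
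structures do not classify ergodic transformations up to isomorphism. Foreman,
Rudolph and Weiss \cite{FRW} proved that the set of isomorphic pairs of ergodic
transformations is a complete analytic \emph{set}, and Gerber and Kunde
\cite{GK} did the same for Kakutani equivalence. Questions on the exact degrees
of these two relations are collected in \cite{open}. We know of no earlier
determination of the degree of weak isomorphism. Completeness as an
\emph{equivalence relation} is a stronger property than completeness as a set,
and isomorphism does not have it.

\begin{cor}\label{cor}
For each $0<h\leq\infty$, there is a K-automorphism of entropy $h$ whose weak
isomorphism class is not Borel. Isomorphism of systems is Borel reducible to
weak isomorphism, but weak isomorphism is not Borel reducible to the orbit
relation of any Borel action of a Polish group, and in particular not to
isomorphism.
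\end{cor}

The systems in Theorem \ref{main} are random walks in random sceneries,
relatives of the $T,T^{-1}$ transformation studied by Kalikow \cite{Ka}. Several
tools in the proof are borrowed. Iterated transportation metrics, and the
counting of tree automorphisms that bounds them from below, come from Vershik's
theory of filtrations \cite{Ve}; see \cite{HH} for their use on sceneries.
Ornstein and Weiss \cite{OW} recognised processes from the empirical
distribution of blocks in one sample. Austin \cite{Au} used concentration of
measure to recover information about a scenery from an abstract isomorphism.
What we add is a way of recovering \emph{which} walks of the source drive a
given scenery of the factor. It is this that produces a branch of a tree.

\section{The completeness method}

A tree $T$ is \emph{normal} if $(u,s')\in T$ whenever $(u,s)\in T$ and
$s\leq s'$ coordinatewise. The normal trees form a compact subset of
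$2^{\mathsf T}$. For a tree $T$ put
\[
A(T)=\{\alpha\in2^\om:\exists\gamma\in\om^\om\ \forall k\
(\alpha|k,\gamma|k)\in T\}.
\]
For normal trees write $S\leq T$ if there is $\beta\in\om^\om$ such that
$(u,s+\beta|k)\in T$ for every $(u,s)\in S$ of length $k$. We use the following
result, which rests on the representation theorem of \cite{LR}.

\begin{thm}[Ferenczi, Louveau and Rosendal \cite{FLR}]\label{flr}
For every analytic quasiorder $R$ on a standard Borel space, there is a Borel
map $x\mapsto T_x$ into the normal trees such that $xRy$ implies
$T_x\leq T_y$, while $\neg\,xRy$ implies $A(T_x)\not\subseteq A(T_y)$.
\end{thm}

Call $\phi\colon S\to T$ an \emph{embedding} if it is a type-preserving
isomorphism of $S$ onto a tree $\phi[S]\subseteq T$. If $S\leq T$ is witnessed
by $\beta$, then adding $\beta$ to the second coordinate is an embedding.

\begin{prop}\label{criterion}
Let $T\mapsto X_T$ be a Borel map from trees to $\Aut$ such that
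\begin{itemize}
\item[(a)] $X_S\fac X_T$ whenever $S$ embeds in $T$;
\item[(b)] $A(S)\subseteq A(T)$ whenever $X_S\fac X_T$.
\end{itemize}
Then every analytic quasiorder has a Borel reduction to $\fac$, and every
analytic equivalence relation has a Borel reduction to weak isomorphism, with
values among the $X_T$.
\end{prop}

\begin{proof}
With $T_x$ as in Theorem \ref{flr}, we have $xRy$ if and only if
$X_{T_x}\fac X_{T_y}$. If $R$ is symmetric, this is also equivalent to weak
isomorphism of the two systems.
\end{proof}

\section{Weak isomorphism in entropy zero}

Rudolph \cite{Ru} constructed a mixing transformation $U$ of entropy zero, on a
non-atomic space $(Y,\nu)$, with the following property. In any ergodic joining
of finitely many positive powers $U^{l_1},\dots,U^{l_n}$, the coordinates fall
into mutually independent classes. Within each class the exponent $l_i$ is
constant, and any two coordinates are almost surely related by a fixed power of
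$U$.

Fix an injection $l$ of $2^{<\om}$ into the positive integers. For a node $t$,
let $O_t$ be the set of functions from $\{r:r\subseteq t\}$ to $\Z/2$, and for
a tree $T$ let $O_T=\bigsqcup_{t\in T}O_t$. The compact group $K_T=(\Z/2)^T$
acts on $O_T$ by adding restrictions, and its orbits are the sets $O_t$. Let
$\tilde X_T$ be the product system on $Y^{O_T}$ that acts by $U^{l(u_t)}$ on
each coordinate in $O_t$. It commutes with the action of $K_T$ by permutation
of coordinates. We put
\[
X_T=\tilde X_T/K_T.
\]
This is a mixing system of entropy zero. To place all $X_T$ on one space, add a
fixed point $*$ to $Y$ and give the value $*$ to the coordinates outside $O_T$.
By Section 3, the map $T\mapsto X_T$ is Borel.

\begin{proof}[Proof of Theorem \ref{zero}]
We check the conditions of Proposition \ref{criterion}. If $\phi$ embeds $S$ in
$T$, then $X_S\cong X_{\phi[S]}$, and forgetting coordinates gives
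$X_{\phi[S]}\fac X_T$. This is (a).

For (b), let $X_S\fac X_T$ and $\alpha\in A(S)$. Choose a branch
$L=\{t_0\subsetneq t_1\subsetneq\cdots\}$ of $S$ with $u_{t_k}=\alpha|k$. There
is then a factor map $\pi\colon X_T\to X_L$. Take an ergodic component of the
relatively independent joining of $\tilde X_T$ and $\tilde X_L$ over $X_L$. This
gives random points $x\in Y^{O_T}$ and $y\in Y^{O_L}$ with
\[
K_Ly=\pi(K_Tx)\quad\text{almost surely.}
\]
For $j\in O_{t_k}$, the coordinate $y_j$ lies in a finite set determined by
$x$. As $\nu$ is non-atomic, $y_j$ is not independent of $x$. By Rudolph's
property, $y_j=U^{n_j}x_{i(j)}$ almost surely, for some integer $n_j$ and some
$i(j)\in O_r$ with $u_r=\alpha|k$. The map $i\colon O_L\to O_T$ is injective,
because the $y_j$ are independent.

Put $\psi(x)=(U^{n_j}x_{i(j)})_j$. For $\kappa\in K_T$ and almost every $x$ we
have $\psi(\kappa x)\in K_L\psi(x)$. Choose such an $x$ whose coordinates lie
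on pairwise distinct $U$-orbits. Comparing orbits, we find $\kappa'\in K_L$
with
\[
\kappa\, i(j)=i(\kappa'j)\qquad\text{for all }j\in O_L.
\]
So $i[O_{t_k}]$ is $K_T$-invariant. By cardinality, it equals $O_{r_k}$ for a
single node $r_k\in T$ of type $\alpha|k$.

Suppose $r_k\not\subseteq r_{k+1}$, and let $\kappa$ be the indicator of
$\{r_k\}$. It acts trivially on $O_{r_{k+1}}$. Hence $\kappa'$ acts trivially
on $O_{t_{k+1}}$, and therefore on $O_{t_k}$. But then $\kappa$ acts trivially
on $O_{r_k}$, which is false. So the $r_k$ form a branch of $T$, and
$\alpha\in A(T)$.
\end{proof}

\section{A tree of random sceneries}

Fix $0<h\leq\infty$. We attach a random walk to each node of $\mathsf T$, and a
random scenery to each node $t$ of a given tree. The scenery at $t$ is read
along the walks of all initial segments of $t$ together. Each walk moves on
infinitely many widely separated time scales, and its speed records the type of
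its node.

\subsection*{The walks}
Choose a bijection $\#\colon\mathsf T\to\{1,2,\dots\}$ with $\#r\leq\#t$
whenever $r\subseteq t$. Choose $\lambda_u\in\,]\frac12,1[$ for $u\in2^{<\om}$
so that the logarithms of the numbers
\[
p_u=\tfrac12\big(1+e^{-2\lambda_u}\big)
\]
are linearly independent over $\Q$. This is possible because at each step only
countably many values must be avoided. Finally, choose integers
$1=N_0<\tau_1<N_1<\tau_2<\cdots$, with $N_{n-1}$ dividing $N_n$, such that
\begin{gather}
\tau_n\geq4^nN_{n-1},\qquad
\sum_nn\,\eta(1/\tau_n)<\min(h,1),\label{slow}\\
3\,n^{N_{n-1}+1}\sqrt{\tau_nN_{n-1}/N_n}\leq2^{-n}.\label{long}
\end{gather}
Here $\eta$ is the binary entropy function. Note that $N_n\geq2^{n(n+1)}$ and
$N_{n-1}\geq n$.

The set of \emph{coordinates} is $\cC=\{(t,m):t\in\mathsf T,\ m\geq\#t\}$, and
$m$ is the \emph{level} of $(t,m)$. There are $m$ coordinates of level $m$. For
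$c=(t,m)$, let $(g_c(i))_{i\in\Z}$ be the stationary Markov chain on $\Z/2$ that
changes state with probability $\lambda_{u_t}/\tau_m$ at each step. These chains
are taken independent, and $g(i)=(g_c(i))_{c\in\cC}$.

For $\cD\subseteq\cC$, let $g_\cD(i)$ be $g(i)$ with the coordinates outside
$\cD$ replaced by $0$, and let $Z_\cD$ be the shift on the process $g_\cD$. We
write $g_{\leq n}$ and $g_{>n}$ when $\cD$ is the set of coordinates of level at
most $n$, or greater than $n$. By (F1), each $Z_\cD$ is Bernoulli. By
\eqref{slow}, $h(Z_\cC)<\min(h,1)$. Let $B$ be the shift on a further
independent i.i.d.\ process $b$, of entropy $h-h(Z_\cC)$.

Since $\sum m/\tau_m<\infty$, the vector $g(i)+g(i+1)$ almost surely has finite
support. Let $\cQ_n$ be the event that $g_{>n}$ is constant on the time interval
$[0,N_n]$. By \eqref{slow},
\begin{equation}\label{quiet}
1-\Prob(\cQ_n)\leq N_n\sum_{m>n}\frac m{\tau_m}\leq\sum_{m>n}m4^{-m}
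\longrightarrow0.
\end{equation}

\subsection*{The sceneries}
For a node $t$ put
\[
\cC_t=\{(r,m)\in\cC:r\subseteq t\},\qquad G_t=\bigoplus_{\cC_t}\Z/2.
\]
A \emph{scenery} on a tree $T$ is an element $\theta$ of
$\prod_{t\in T}\T^{G_t}$, and this space carries the product measure. Suppose
that $x\in(\Z/2)^\cC$, and that its restriction $x_t$ to $\cC_t$ has finite
support for each $t\in T$. We then define $x\cdot\theta$ by
\[
(x\cdot\theta)_t(y)=\theta_t(y+x_t).
\]

\begin{defi}
For a tree $T$, the system $W_T$ is given by
\[
W_T(b,g,\theta)=\big(\sigma b,\ \sigma g,\ (g(0)+g(1))\cdot\theta\big),
\]
where $\theta$ is a scenery on $T$, independent of $(b,g)$.
\end{defi}

Thus the scenery at time $i$ is $(g(0)+g(i))\cdot\theta$. All the walks are
present whatever $T$ is. Extending $\theta$ by $0$ at the nodes outside $T$, we
see from Section 3 that $T\mapsto W_T$ is Borel.

For $\cD\subseteq\cC$, let $W(T,\cD)$ be the system defined in the same way,
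but without $b$ and with $\cC$ replaced by $\cD$ throughout. The first lemma
says that finitely many levels of each walk can be split off.

\begin{lemma}\label{split}
Let $\cC=\cD\sqcup\cE$, where $\cC_t\cap\cE$ is finite for every $t\in T$. Then
\[
W_T\cong(B\times Z_\cE)\times W(T,\cD).
\]
The second factor is generated by $g_\cD$ and $g_\cE(0)\cdot\theta$.
\end{lemma}

\begin{proof}
Put $\theta'=g_\cE(0)\cdot\theta$. The change of variables
$(b,g,\theta)\mapsto(b,g,\theta')$ preserves the measure, and
\[
\theta'\circ W_T=(g_\cE(1)+g(0)+g(1))\cdot\theta
=(g_\cD(0)+g_\cD(1))\cdot\theta'.
\]
So $W_T$ is the product of $B\times Z_\cE$ and the system on the pairs
$(g_\cD,\theta')$. Write $G_t=H_t\oplus G_t'$, where $H_t$ is the finite
subgroup supported on $\cE$ and $G_t'$ is the subgroup supported on $\cD$. Then
$\theta_t'$ is an i.i.d.\ function on $G'_t$ with values in $\T^{H_t}$. As
$\T^{H_t}$ and $\T$ are isomorphic probability spaces, the second system is
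isomorphic to $W(T,\cD)$.
\end{proof}

\begin{prop}\label{positive}
If $S$ embeds in $T$, then $W_S\fac W_T$.
\end{prop}

\begin{proof}
Let $\phi$ be an embedding, and put
\[
\cD=\{(t,m):t\in S,\ m\geq\max(\#t,\#\phi(t))\},\qquad
\cD'=\{(\phi(t),m):(t,m)\in\cD\}.
\]
Since $\phi$ preserves types, corresponding chains have the same law. Hence
$W(S,\cD)\cong W(\phi[S],\cD')$ and $h(Z_\cD)=h(Z_{\cD'})$. As $h(Z_\cC)$ is
finite, the Bernoulli shifts $Z_{\cC\setminus\cD}$ and $Z_{\cC\setminus\cD'}$
have equal entropy, and so they are isomorphic. Lemma \ref{split} now gives
$W_S\cong W_{\phi[S]}$. The latter is obtained from $W_T$ by forgetting some
sceneries.
\end{proof}

\subsection*{Local observables}
Let $G_{t,n}$ be the subgroup of $G_t$ supported on the levels at most $n$.
Then $2^n\leq|G_{t,n}|\leq2^{n^2}$. For a tree $T$, let
$T_w=\{t\in T:\#t\leq w\}$, which is a finite tree.

An \emph{observable} of $W_T$ is a measurable function $F$ with values in a
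finite set $P$. Its \emph{$n$-name} is the word
$F^n=(F\circ W_T^i)_{0\leq i<N_n}$. We call $F$ \emph{local}, of \emph{range}
$w$, if it depends only on $b(i)$ and $g_{\leq w}(i)$ for $|i|\leq w$, and on
$\theta_t(x)$ for $t\in T_w$ and $x\in G_{t,w}$. Every observable agrees with a
local one outside a set of arbitrarily small measure.

Let $F$ have range $w$, and let $n\geq w$. An \emph{$n$-scenery} is an element
$\vartheta$ of $\prod_{t\in T_w}\T^{G_{t,n}}$. Its arguments $(t,x)$ are called
\emph{sites}. A \emph{random} $n$-scenery is one distributed according to the
product measure. For fixed $\vartheta$, put
\[
a_i(\vartheta)=F\big(\sigma^ib,\ \sigma^ig,\ g_{\leq n}(i)\cdot\vartheta\big),
\qquad a(\vartheta)=(a_i(\vartheta))_{0\leq i<N_n}.
\]
The sequence $(a_i(\vartheta))_i$ is a stationary function of
$(b,g_{\leq n})$. It is what $F$ would see if the levels above $n$ were frozen.

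Let $\theta^{[n]}$ be the restriction of $g_{\leq n}(0)\cdot\theta$ to the
sites. It is a random $n$-scenery, independent of $(b,g)$, and
\begin{equation}\label{frozen}
F=a_0(\theta^{[n]})\ \text{ everywhere},\qquad
F^n=a(\theta^{[n]})\ \text{ on }\cQ_n.
\end{equation}

Suppose that $\vartheta$ and $\vartheta'$ differ only at the site $(t,x)$. Then
$a_i(\vartheta)\neq a_i(\vartheta')$ is possible only if
$g_{\leq n}(i)_t\in x+G_{t,w}$. Since $g_{\leq n}(i)_t$ is uniform on $G_{t,n}$,
\begin{equation}\label{site}
\Prob\big(a_i(\vartheta)\neq a_i(\vartheta')\big)\leq
c_{t,x}:=\frac{|G_{t,w}|}{|G_{t,n}|},
\qquad\text{and}\qquad
\sum_{(t,x)}c_{t,x}^2\leq w\,4^{w^2}2^{-n}.
\end{equation}

\begin{prop}\label{K}
For every tree $T$, the system $W_T$ is a K-automorphism of entropy $h$.
\end{prop}

\begin{proof}
Let $\mathcal F_n$ be the $\sigma$-algebra generated by $g_{>n}$ and
$g_{\leq n}(0)\cdot\theta$. By Lemma \ref{split}, it is a factor whose
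independent complement $(b,g_{\leq n})$ is Bernoulli. Let $F$ be local and
$p\in P$. By \eqref{frozen}, for large $n$,
\[
\Prob(F=p\mid\mathcal F_n)=f_n(\theta^{[n]}),\qquad\text{where }
f_n(\vartheta)=\Prob(a_0(\vartheta)=p).
\]
By \eqref{site} and (F3), the variance of $f_n(\theta^{[n]})$ tends to $0$. So
a set in $\bigcap_n\mathcal F_n$ is independent of every local observable, and
is therefore trivial. By (F2), invariant sets belong to every $\mathcal F_n$,
so $W_T$ is ergodic. By (F2) again, the Pinsker algebra is contained in every
$\mathcal F_n$, so it is trivial too.

For the entropy, let $F$ record the integers $\lfloor q\,\theta_t(x)\rfloor$
for $t\in T_w$ and $x\in G_{t,w}$, where $\T$ is identified with $[0,1[$. Given
$(b,g)\in\cQ_n$, the name $F^n$ takes at most $q^{w2^{n^2}}$ values. Hence
\[
H(F^n\mid b,g)\leq w2^{n^2}\log q+(1-\Prob(\cQ_n))N_n\log|P|=o(N_n).
\]
Taking $q=2^w$ and letting $w\to\infty$, these observables generate the
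scenery. So $W_T$ has relative entropy zero over $B\times Z_\cC$, and
$h(W_T)=h(B)+h(Z_\cC)=h$.
\end{proof}

\section{Iterated empirical measures}

A factor map can be approximated by a local rule, but only up to a small
proportion of errors in each name. We need a summary of a name that tolerates
such errors, forgets the path of the walks, and remembers the scenery.

Let $\cM_0=P$, with the discrete metric $\rho$. Let $\cM_n$ be the set of
finitely supported probability measures on $\cM_{n-1}$, with the transportation
metric
\[
\rho(\mu,\mu')=\min\big\{\E\rho(\xi,\xi'):\xi\text{ has law }\mu,\
\xi'\text{ has law }\mu'\big\}.
\]
Each $\cM_n$ has diameter at most $1$. We associate a point $[a]\in\cM_n$ with
each word $a\in P^{N_n}$. For $n=0$, let $[a]=a$. For $n>0$, cut $a$ into
consecutive \emph{blocks} $a^{(j)}$ of length $N_{n-1}$, and let $[a]$ be the
average of the Dirac masses at the points $[a^{(j)}]$. Matching blocks in order
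shows that
\begin{equation}\label{hamming}
\rho([a],[a'])\leq\bar d(a,a'),
\end{equation}
where $\bar d$ is the normalised Hamming distance.

For the moment, fix a local observable $F$ of $W_T$, of range $w$. For an
$n$-scenery $\vartheta$, let $\Phi_n(\vartheta)\in\cM_n$ be the law of
$[a^{(0)}]$, where $a^{(0)}$ is the first block of $a(\vartheta)$.

\begin{lemma}\label{lln}
If $n\geq\max(w,|P|)$, then
$\E\rho([a(\vartheta)],\Phi_n(\vartheta))\leq2^{-n}$ for every $n$-scenery
$\vartheta$.
\end{lemma}

\begin{proof}
Write $N=N_{n-1}$, so that $w\leq N$. The blocks $a^{(j)}$ of $a(\vartheta)$
form a stationary sequence, and $a^{(j)}$ depends only on $(b,g_{\leq n})$
during the times $[(j-1)N,(j+2)N-1]$. The process $g_{\leq n}$ consists of at
most $n^2$ independent chains. From any initial state, after $k$ steps, each is
within $(1-1/\tau_n)^k$ of equilibrium in total variation.

Fix a word $v\in P^N$. It follows that for $k\geq3$ the events $a^{(j)}=v$ and
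$a^{(j+k)}=v$ have covariance at most $n^2(1-1/\tau_n)^{k-2}$. So the frequency
of $v$ among the $N_n/N$ blocks has variance at most
\[
(5+2n^2\tau_n)N/N_n\leq9n^2\tau_nN/N_n.
\]
There are at most $n^N$ words $v$. By \eqref{long}, the expected total
variation distance between the empirical distribution of the blocks and the law
of $a^{(0)}$ is at most $2^{-n}$. This distance dominates
$\rho([a(\vartheta)],\Phi_n(\vartheta))$.
\end{proof}

For a set $J$ of nodes, let $J^\uparrow$ consist of the nodes having an initial
segment in $J$. Let $\vartheta$ be a random $n$-scenery, and let $\vartheta^J$
be obtained by replacing $\vartheta_t$ with an independent copy for each
$t\in T_w\cap J^\uparrow$. The \emph{influence} of $J$ on $F$ is
\[
I_n(J)=\E\rho\big(\Phi_n(\vartheta),\Phi_n(\vartheta^J)\big).
\]
It depends only on $J\cap T_w$, and $I_n(\emptyset)=0$.

\begin{lemma}\label{influence}
We have $I_n(J\cup J')\leq I_n(J)+I_n(J')$. If $J\subseteq(J')^\uparrow$, then
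$I_n(J)\leq2I_n(J')$.
\end{lemma}

\begin{proof}
Use independent copies for the different replacements. The pair
$(\vartheta,(\vartheta^J)^{J'})$ has the law of
$(\vartheta,\vartheta^{J\cup J'})$. If $J\subseteq(J')^\uparrow$, then
$(\vartheta^J,\vartheta^{J'})$ has the law of $(\vartheta,\vartheta^{J'})$.
Both claims now follow from the triangle inequality.
\end{proof}

Influences can be observed by comparing two names, taken so far apart that
level $n+1$ has had time to move. Define the random set and the random variable
\begin{align*}
J_n&=\{t:\#t\leq n+1,\ g_{(t,n+1)}(0)\neq g_{(t,n+1)}(\tau_{n+1})\},\\
\Delta_n(F)&=\rho\big([F^n],\,[F^n\circ W_T^{\tau_{n+1}}]\big).
\end{align*}
The events $t\in J_n$ are independent, and for each fixed $t$,
\begin{equation}\label{rates}
\Prob(t\notin J_n)=
\tfrac12\Big(1+\big(1-2\lambda_{u_t}/\tau_{n+1}\big)^{\tau_{n+1}}\Big)
\longrightarrow p_{u_t}\in\,]0,1[.
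\end{equation}

\begin{prop}\label{twotimes}
For every local observable $F$, the difference $\Delta_n(F)-I_n(J_n)$ tends to
$0$ in probability.
\end{prop}

\begin{proof}
Write $\tau=\tau_{n+1}$. By \eqref{quiet}, \eqref{frozen} and Lemma \ref{lln},
$\rho([F^n],\Phi_n(\theta^{[n]}))$ tends to $0$ in probability. By invariance of
the measure, this remains true after composing with $W_T^\tau$. We may
therefore replace $\Delta_n(F)$ by
\[
\rho\big(\Phi_n(\theta^{[n]}),\,\Phi_n(\theta^{[n]}\circ W_T^\tau)\big).
\]

Now $\theta^{[n]}\circ W_T^\tau$ is the restriction to the sites of
$z\cdot(g_{\leq n}(0)\cdot\theta)$, where $z=g_{>n}(0)+g_{>n}(\tau)$. On
$\cQ_{n+1}$, the vector $z$ is the indicator of $J_n\times\{n+1\}$. So $z_t=0$
if $t\notin J_n^\uparrow$, and otherwise $z_t+G_{t,n}$ is disjoint from
$G_{t,n}$. Thus, conditionally on any $(b,g)\in\cQ_{n+1}$, the pair
$(\theta^{[n]},\theta^{[n]}\circ W_T^\tau)$ has the law of
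$(\vartheta,\vartheta^{J})$, with $J=J_n$.

By \eqref{site} and \eqref{hamming}, changing a scenery at the site $(t,x)$
moves $\Phi_n$ by at most $c_{t,x}$. By (F3), the variable
$\rho(\Phi_n(\vartheta),\Phi_n(\vartheta^J))$ has variance at most
$4w\,4^{w^2}2^{-n}$, for every $J$. Its mean is $I_n(J)$, and
$\Prob(\cQ_{n+1})\to1$.
\end{proof}

It remains to see that influences do not all vanish in the limit.

\begin{lemma}\label{separation}
For each $t\in T$ there is a local observable $F_t$ of $W_T$ whose influences
satisfy
\[
I_n(J)=0\ \text{ if }t\notin J^\uparrow,\qquad
\liminf_nI_n(J)\geq\tfrac14\ \text{ if }t\in J^\uparrow.
\]
\end{lemma}

\begin{proof}
Let $k$ be the number of initial segments of $t$. Put $Q=2^k$,
$q=(4\,Q!)^2$ and $w=\max(q,\#t)$. Let $P=\{0,\dots,q-1\}$ and
\[
F_t=\Big\lfloor q\sum_{x\in G_{t,w}}\theta_t(x)\Big\rfloor,
\]
where the sum is taken in $\T$ and then represented in $[0,1[$. This observable
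has range $w$ and depends only on $\theta_t$, which gives the first assertion.

Let $\Lambda=(\Z/2)^k$. For $n\geq w$, identify $G_{t,n}/G_{t,w}$ with
$\Lambda^{n-w}$, one factor for each of the levels $w+1,\dots,n$. Applying the
formula for $F_t$ on each coset turns an $n$-scenery $\vartheta$ into a function
$\bar\vartheta\colon\Lambda^{n-w}\to P$. If $\vartheta$ is random, the values of
$\bar\vartheta$ are independent and uniform. The letter $a_i(\vartheta)$ is the
value of $\bar\vartheta$ at the coset of $g_{\leq n}(i)_t$.

For $f\colon\Lambda^{n-w}\to P$, define $\langle f\rangle\in\cM_n$ as follows.
If $n=w$, then $f$ is a letter, and $\langle f\rangle=[ff\cdots f]$. If $n>w$,
then $\langle f\rangle$ is the average of the Dirac masses at
$\langle f(\cdot,y)\rangle$, where $y\in\Lambda$ is the variable of level $n$.

We first show that $\Phi_n(\vartheta)$ is close to
$\langle\bar\vartheta\rangle$. Put
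\[
e_n=\sup_\vartheta\E\rho\big([a(\vartheta)],\langle\bar\vartheta\rangle\big),
\]
so that $e_w=0$. For $n>w$, let $y\in\Lambda$ be the state at time $0$ of the
$k$ chains of level $n$ in $\cC_t$. It is uniformly distributed. Except with
probability at most $kN_{n-1}/\tau_n\leq k4^{-n}$, these chains do not move
during the first block. That block is then the word read from
$\bar\vartheta(\cdot,y)$ by the chains of lower level, which are independent of
level $n$. Coupling it with $\langle\bar\vartheta(\cdot,y)\rangle$ gives
\[
\rho\big(\Phi_n(\vartheta),\langle\bar\vartheta\rangle\big)\leq
e_{n-1}+k4^{-n}.
\]
By Lemma \ref{lln}, $e_n\leq e_{n-1}+k4^{-n}+2^{-n}$. Therefore, for all $n>w$
and all $\vartheta$,
\begin{equation}\label{close}
\rho\big(\Phi_n(\vartheta),\langle\bar\vartheta\rangle\big)\leq
\sum_{m>w}(k4^{-m}+2^{-m})\leq\tfrac18.
\end{equation}

We next separate independent sceneries. By Birkhoff's theorem, the
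transportation distance between two averages of $Q$ Dirac masses is attained by
a permutation. View $\Lambda^{n-w}$ as the set of $M=Q^{n-w}$ leaves of a
$Q$-ary rooted tree, with level $n$ next to the root. By induction,
\[
\rho(\langle f\rangle,\langle f'\rangle)=\min_\chi\bar d(f\circ\chi,f'),
\]
where $\chi$ runs over the automorphisms of this tree. There are at most
$(Q!)^M$ of these. Let $f$ and $f'$ be independent and uniform. For a given
$\chi$, the functions $f\circ\chi$ and $f'$ agree on at least half of the leaves
with probability at most $2^Mq^{-M/2}$. Hence
\[
\Prob\big(\rho(\langle f\rangle,\langle f'\rangle)\leq\tfrac12\big)\leq
(Q!)^M2^Mq^{-M/2}=2^{-M}.
\]
If $t\in J^\uparrow$, then $\vartheta_t$ and $\vartheta^J_t$ are independent.
With \eqref{close} we obtain $I_n(J)\geq\frac14(1-2^{-M})$, and $M\to\infty$ as
$n\to\infty$.
\end{proof}

\section{Weak isomorphism of K-automorphisms}

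We can now show that a factor map must carry each branch of the target to a
branch of the source with the same types.

\begin{prop}\label{negative}
If $W_S\fac W_T$, then $A(S)\subseteq A(T)$.
\end{prop}

\begin{proof}
Let $\pi$ be a factor map from $W_T$ onto $W_S$, and let $\alpha\in A(S)$.
Choose a branch $t_0\subsetneq t_1\subsetneq\cdots$ of $S$ with
$u_{t_k}=\alpha|k$. We work on the probability space of $W_T$. There $J_n$ is
the random set defined by the walks of $W_T$, and $J'_n$ denotes the
corresponding random set of $W_S$, composed with $\pi$. Let $E_{n,k}$ be the
event that $J'_n$ contains none of $t_0,\dots,t_k$. By \eqref{rates},
\begin{equation}\label{target}
E_{n,k+1}\subseteq E_{n,k},\qquad
\lim_n\Prob(E_{n,k})=\prod_{j\leq k}p_{\alpha|j}.
\end{equation}
The plan is to express $E_{n,k}$ through the walks of $W_T$.

Fix $k$, and let $F'=F_{t_k}$ be the observable of $W_S$ given by Lemma
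\ref{separation}. Choose a local observable $F$ of $W_T$, of some range $w$,
with
\[
\Prob(F\neq F'\circ\pi)<0.01.
\]
Let $I_n$ and $I_n'$ be the influences on $F$ and $F'$. Since $W_T$ is ergodic,
the $n$-names of $F$ and $F'\circ\pi$ are within $0.01$ in $\bar d$, with
probability tending to $1$. The same holds for the names that begin at time
$\tau_{n+1}$. By \eqref{hamming},
\[
\Prob\big(|\Delta_n(F)-\Delta_n(F')\circ\pi|\leq0.02\big)\longrightarrow1.
\]
Apply Proposition \ref{twotimes} to both systems. With probability tending to
$1$, we get $|I_n(J_n)-I'_n(J'_n)|<0.03$. By Lemma \ref{separation},
$I_n'(J_n')=0$ on $E_{n,k}$, while for large $n$ it exceeds $0.24$ outside
$E_{n,k}$. So, except on a set whose measure tends to $0$,
\begin{equation}\label{gap}
I_n(J_n)<0.03\ \text{ on }E_{n,k},\qquad
I_n(J_n)>0.21\ \text{ outside }E_{n,k}.
\end{equation}

By \eqref{rates}, each of the finitely many sets $J\subseteq T_w$ equals
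$J_n\cap T_w$ with probability bounded away from $0$. Hence, for large $n$, no
$J\subseteq T_w$ has $I_n(J)\in[0.03,0.21]$. Call $J$ \emph{small} if
$I_n(J)<0.03$. This gap and Lemma \ref{influence} show that the union of two
small sets is small, and that $J$ is small whenever
$J\subseteq(J')^\uparrow$ for a small $J'$. It follows that
\[
D_{n,k}=\{t\in T_w:\{t\}\text{ is not small}\}
\]
is closed under initial segments, and that $J$ is small if and only if
$J\cap D_{n,k}=\emptyset$. Now \eqref{gap} says that
\begin{equation}\label{match}
\Prob\big(E_{n,k}\bigtriangleup\{J_n\cap D_{n,k}=\emptyset\}\big)
\longrightarrow0\qquad(n\to\infty).
\end{equation}

For each $k$, the sets $D_{n,k}$ lie in one finite subset of $T$. By a diagonal
argument, there is a subsequence of $n$ along which every $D_{n,k}$ is
eventually equal to a set $D_k$. Taking limits of probabilities in
\eqref{match}, and using \eqref{rates} and \eqref{target}, we obtain
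\[
\prod_{t\in D_k}p_{u_t}=\prod_{j\leq k}p_{\alpha|j}.
\]
The numbers $\log p_u$ are linearly independent over $\Q$. So $D_k$ contains
exactly one node of type $\alpha|j$ for each $j\leq k$, and no other nodes.
Being closed under initial segments, $D_k$ is the set of initial segments of a
single node $r_k\in T$ of type $\alpha|k$.

Finally, suppose that $r_k\notin D_{k+1}$. By \eqref{rates}, the event that
$r_k\in J_n$ and $J_n\cap D_{k+1}=\emptyset$ has probability bounded away from
$0$. By \eqref{match}, along our subsequence, this event is contained in
$E_{n,k+1}\setminus E_{n,k}$ up to a set of measure tending to $0$. But that
difference is empty. Hence $r_k\subseteq r_{k+1}$ for every $k$, and
$\alpha\in A(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $T\mapsto W_T$ is Borel. By Proposition \ref{K}, its values are
K-automorphisms of entropy $h$. Propositions \ref{positive} and \ref{negative}
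are conditions (a) and (b) of Proposition \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $A\subseteq2^\om$ be analytic and not Borel. Let $E$ be the analytic
equivalence relation whose classes are $A$ and the singletons outside $A$. By
Theorem \ref{main}, there is a Borel reduction $f$ of $E$ to weak isomorphism
whose values are K-automorphisms of entropy $h$. For $x\in A$, the preimage
under $f$ of the weak isomorphism class of $f(x)$ is $A$. So this class is not
Borel.

Orbits of Borel actions of Polish groups are Borel \cite[Theorem 15.14]{Ke},
and therefore so are the classes of any relation that is Borel reducible to an
orbit relation. This gives the non-reducibility. Isomorphism, being analytic,
reduces to weak isomorphism by Theorem \ref{main}.
\end{proof}

Our K-automorphisms can have any finite positive entropy, but the construction
gives no smooth models for them. We leave the following open.

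\begin{prob}
Is weak isomorphism a complete analytic equivalence relation on the ergodic
volume-preserving $C^\infty$ diffeomorphisms of some compact manifold?
\end{prob}

\end{document}
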